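\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\p{\partial}
\def\hM{\widehat{M}}
\def\hU{\widehat{U}}

\begin{document}
\title{Period Mappings of Primitive Forms for Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study K.~Saito's problems on the injectivity, the image and the inverse of the period mapping of a primitive form, for isolated singularities in $\CC^3$ with non-degenerate intersection form.
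In geometric genus one, the mapping has finite fibers and Eisenstein series separate its general fibers.
In higher geometric genus, almost every vector satisfying Riemann's relations is attained infinitely often, and no inversion by automorphic functions exists.
For weighted homogeneous singularities, the mapping is injective exactly for the simple singularities and for the $14+8$ weight systems with $\varepsilon=-1$.
\end{abstract}
\maketitle

\section{Introduction}

K.~Saito introduced primitive forms in order to extend the theory of elliptic integrals to isolated hypersurface singularities \cite{S2}.
A primitive form gives a Frobenius structure on the base $M$ of a universal unfolding.
Its integrals over vanishing cycles give a period mapping from a covering of $M$ to a vector space of the same dimension.
Saito asked whether this mapping is injective, what its image is, and whether it can be inverted by automorphic functions such as Eisenstein series \cite{S2,S4}.
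The last question is known as Jacobi's inversion problem.

The known answers concern conformal dimension at most one: the simple singularities \cite{Br1} and, with an augmented period mapping, the simple elliptic and cusp singularities \cite{Lo1,Lo2}.
The affine cusp polynomials, whose primitive forms were determined by Ishibashi--Shiraishi--Takahashi \cite{IST}, lie in the same range.
Already for Arnold's $14$ exceptional singularities, the primitive form is known only as a power series \cite{LLS}, and the inversion problem has remained open (see \cite{KST,S5}).

In this paper, we shall treat surface singularities beyond this range.
Let $f:(\CC^3,0)\to(\CC,0)$ have an isolated singularity which is not simple.
Denote by $\mu$ its Milnor number, by $p_g$ its geometric genus, by $\Lambda$ its Milnor lattice and by $\Gamma$ its monodromy group.
We assume that $\Lambda$ is non-degenerate, since otherwise the period mapping is nowhere locally injective.
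Let $Z\subset M$ be the locus of surfaces with a non-rational singular point, and let $\hM\to M\setminus Z$ be the branched monodromy covering.
A primitive form defines the period mapping
\[
P:\hM\longrightarrow V:=\Lambda\otimes\CC .
\]
The periods satisfy two relations of Riemann type: $q:=(P,P)$ extends to a flat coordinate on $M$, and $(P,\overline P)$ tends to $+\infty$ at the origin.

Our first result shows that the geometric genus decides whether the inversion is possible.

\begin{thm*}[Theorem~\ref{thm:main}]
For every primitive form and sufficiently small $M$, the following hold.
\begin{enumerate}
\item If $p_g=1$, then $M\setminus Z\to V/\Gamma$ has finite fibers, and the Eisenstein series $\sum_{v\in\Gamma v_0}(P,v)^{-k}$, where $(v_0,v_0)>0$ and $k>\mu$, extend holomorphically to $M$.
\item If $p_g=1$, then finitely many of these series separate the fibers outside a proper analytic subset.
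\item If $p_g\ge2$, then there are $\rho,R>0$ such that every $x\in V$ with
\[
|(x,x)-q(0)|<\rho,\quad (x,\bar x)>R,\quad \Lambda\cap(\RR\,{\rm Re}\,x+\RR\,{\rm Im}\,x)=0
\]
is a period of infinitely many points of $M$.
\item If $p_g\ge2$, then every $\Gamma$-invariant meromorphic function on $P(\hM)$ is locally a function of $(x,x)$.
\end{enumerate}
\end{thm*}

Next, let $f$ be weighted homogeneous of degree $d$ with respect to positive integers $w_1,w_2,w_3$ without a common factor.
Set $\varepsilon:=w_1+w_2+w_3-d$.
There are $14+8$ weight systems with $\varepsilon=-1$ and non-degenerate $\Lambda$, the first $14$ being those of the exceptional singularities \cite{S3,KST}.

\begin{thm*}[Theorem~\ref{thm:torelli}]
The period mapping is injective over some neighborhood of $0\in M$ if and only if $\varepsilon=-1$.
\end{thm*}

This solves the inversion problem for these $22$ weight systems.

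\begin{thm*}[Corollary~\ref{cor:inversion}]
Let $\varepsilon=-1$ and let $M$ be sufficiently small.
Then $P$ is an open embedding, $\cO(M)=\cO(P(\hM))^\Gamma$, and finitely many Eisenstein series determine a general point of $M$.
In particular, the flat coordinates are automorphic functions of the periods.
\end{thm*}

The closest earlier result is due to Looijenga \cite{Lo3}, following Pinkham \cite{Pi} and Brieskorn \cite{Br2}.
For the $14$ exceptional singularities, he described the period mapping on the hypersurface $\{q=0\}$, where the fibers compactify to K3 surfaces and the primitive form is the standard volume form.
We use the same K3 method on this hypersurface.
The new step is Proposition~\ref{prop:flow}, a uniform estimate which moves periods in the $q$-direction without any explicit knowledge of the primitive form.
It is a counterpart for periods of the topological triviality along the Hessian direction \cite{Lo1,Wi}.
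For the quantum cohomology of $\PP^2$, Milanov \cite{Mi} inverted the period mapping near the analogous hypersurface.
The idea of applying Ratner's theorem to periods is due to Kapovich \cite{Ka} and Verbitsky \cite{Ve}.

Some questions are left open.
We do not decide injectivity for all singularities with $p_g=1$ which are not weighted homogeneous.
For $p_g\ge2$, we do not decide which vectors violating the last condition in (iii) are periods.
Augmented period mappings and other dimensions are not considered.

\section{Notations and Terminologies}

\subsection{Universal unfolding and Milnor lattice}

Let $\phi_1=1,\phi_2,\dots,\phi_\mu$ be monomials forming a basis of the Jacobian ring of $f$.
Set
\[
F({\bf x};s):=f({\bf x})+\sum_{i=1}^\mu s_i\phi_i({\bf x}),\qquad
X_s:=\{{\bf x}\in B~|~F({\bf x};s)=0\},
\]
where $B\subset\CC^3$ is a closed Milnor ball and $s$ lies in a small polydisc $M\subset\CC^\mu$.
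All data are taken to be defined near $B\times\overline M$, and we shrink $M$ when necessary.

Let $D\subset M$ be the discriminant.
Let $Z\subset D$ be the closed subset over which $X_s$ has a non-rational singular point.
It is contained in the singular locus of $D$, which has codimension at least two in $M$.

Fix a base point $s_*\notin D$.
Let $\Lambda:=H_2(X_{s_*},\ZZ)$, with the intersection form $(\ ,\ )$.
The monodromy group $\Gamma\subset O(\Lambda)$ is generated by the reflections in vanishing cycles, which have square $-2$.

\subsection{Primitive form}

Let $\zeta=[\varphi({\bf x};s)\,dx_1\wedge dx_2\wedge dx_3]$ be a holomorphic primitive form in the sense of \cite{S2}.
Such forms exist by \cite{MS}; see also \cite{He}.
We may assume that $\varphi$ has no zeros.
Denote by $(\eta,\circ,e,E)$ the associated Frobenius structure on $M$.
The function $\det(E\circ)$ is the product of the critical values, and hence a reduced equation of $D$.

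For a locally constant family of cycles $v$ over $M\setminus D$, set
\[
\omega_s:={\rm Res}_{X_s}\frac{\varphi\,dx_1\wedge dx_2\wedge dx_3}{F},\qquad P_v(s):=\int_v\omega_s .
\]
We shall use the following formulas of K.~Saito, in which gradients are taken with respect to $\eta$.

\begin{prop}[\cite{S1,S2}]\label{prop:saito}
There are constants $r$ and $\kappa\ne0$ such that
\begin{equation}\label{eq:saito}
EP_v=(r-1)P_v,\qquad
\eta(E\circ{\rm grad}\,P_v,\ {\rm grad}\,P_w)=\kappa\cdot(v,w).
\end{equation}
\end{prop}

The constant $r$ is the minimal exponent.
By \eqref{eq:saito}, at any point of $M\setminus D$ the periods over a basis of $\Lambda$ are local coordinates if and only if $\Lambda$ is non-degenerate.

\begin{assum}
Except in Corollary~\ref{cor:finite}, the singularity $f$ is not simple and $\Lambda$ is non-degenerate.
\end{assum}

Thus $0\in Z$, and $\p X_s$ is a rational homology sphere.
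The signature of $\Lambda$ is $(2p_g,\mu-2p_g)$ by \cite{Du}.
We have $\mu-2p_g\ge4$, since $f$ has corank at least two and so deforms to $D_4$.
The assumption excludes the simple elliptic and cusp singularities, so Ebeling's theorem applies.

\begin{prop}[\cite{Eb}]\label{prop:ebeling}
The group $\Gamma$ consists of all isometries of $\Lambda$ which act trivially on $\Lambda^*/\Lambda$ and preserve the orientation of maximal positive definite subspaces.
In particular, it has finite index in $O(\Lambda)$.
\end{prop}

\subsection{Period mapping}

Identify $V:=\Lambda\otimes\CC$ with $H^2(X_{s_*},\CC)$.
The class of $\omega_s$ defines a $\Gamma$-equivariant mapping $P$ from the monodromy covering of $M\setminus D$ to $V$, with $(P,v)=P_v$.
Inverting the matrices in \eqref{eq:saito}, we obtain
\begin{equation}\label{eq:dual}
\bigl(\delta P,\ (E\circ\delta')P\bigr)=\kappa\cdot\eta(\delta,\delta'),\qquad\delta,\delta'\in\cT_M .
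\end{equation}
The case $\delta'=e$ shows that $r\ne1$.

\begin{prop}\label{prop:etale}
The monodromy covering extends to a branched covering $\hM\to M\setminus Z$ with group $\Gamma$, where $\hM$ is a connected complex manifold.
The points over $D$ are those with a non-trivial stabilizer.
The mapping $P$ extends to a local isomorphism $\hM\to V$.
\end{prop}

\begin{proof}
Let $a\notin Z$.
Let $W$ be the product of the Weyl groups of the singular points of $X_a$, and let $\mathfrak h$ be its reflection representation.
By the openness of versality and \cite{Br1}, a neighborhood of $a$ is identified with a neighborhood of the origin in $\mathfrak h/W\times\CC^m$.
Here $D$ is the branch locus, and the local monodromy group is $W\subset\Gamma$.
We complete each component of the covering over this neighborhood to an open subset of $\mathfrak h\times\CC^m$.
Over this subset, the family has a simultaneous resolution on which $\omega_s$ is holomorphic.
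Hence $P$ extends.

By \eqref{eq:dual}, the Jacobian of $P$ with respect to flat coordinates is a constant multiple of $\det(E\circ)^{-1/2}$.
The Jacobian of $\mathfrak h\to\mathfrak h/W$ is a unit times $\det(E\circ)^{1/2}$.
Therefore, the Jacobian of $P$ on $\hM$ has no zeros.
\end{proof}

For a subset $U\subset M$, we denote by $\hU$ its inverse image in $\hM$.
A \emph{period of} $s\in M\setminus Z$ is the value of $P$ at a point over $s$.
The periods of $s$ form one $\Gamma$-orbit.

\begin{defn}
For $x\in V$, set $W_x:=\RR\,{\rm Re}\,x+\RR\,{\rm Im}\,x$, and define
\[
\cP:=\{x\in V~|~(x,\bar x)>|(x,x)|\}.
\]
Equivalently, $x\in\cP$ if $W_x$ is a positive definite plane.
We call $x$ \emph{irrational} if $W_x\cap\Lambda=0$.
\end{defn}

\section{Riemann's Relations}

\subsection{Bilinear relations}

Set $q:=(P,P)$ and $h:=(P,\overline P)$.
These are continuous functions on $M\setminus Z$.
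Fix flat coordinates on $M$ centered at $0$, with coordinate vector fields $\p_1,\dots,\p_\mu$.
We measure distances in $M$ by these coordinates.

\begin{prop}\label{prop:riemann}
If $M$ is sufficiently small, the following hold.
\begin{enumerate}
\item The function $q$ extends holomorphically to $M$, and $dq=\frac{2\kappa}{r-1}\eta(e,\cdot)$.
\item We have $h(s)\to+\infty$ as $s$ tends to a point of $Z$. Moreover, $P(\hM)\subset\cP$.
\item There is a constant $C_0$ such that $\bigl|\bigl((E\circ\p_i)P,\overline P\bigr)\bigr|\le C_0h$ on $M\setminus D$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (i) is the case $\delta'=e$ of \eqref{eq:dual}.

Let $\alpha,\beta$ be closed $2$-forms on $X_s$, where $s\notin D$.
Since $H^2(\p X_s,\CC)=0$, we can write $\alpha|_{\p X_s}=d\theta$.
Stokes' theorem gives
\[
([\alpha],[\beta])=\int_{X_s}\alpha\wedge\beta-\int_{\p X_s}\theta\wedge\beta .
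\]
Take $\alpha=\psi\omega_s$ and $\beta=\bar\omega_s$, where $\psi$ is holomorphic near $B\times\overline M$.
The boundaries $\p X_s$ form a trivial bundle over all of $\overline M$.
Using Green's operator, we can choose $\theta$ to depend continuously on $s\in\overline M$.
Therefore,
\begin{equation}\label{eq:stokes}
([\psi\omega_s],[\bar\omega_s])=\int_{X_s}\psi\,\omega_s\wedge\bar\omega_s+O(1)
\end{equation}
uniformly on $M\setminus D$.
The form $\omega_s\wedge\bar\omega_s$ is a positive volume form, and the case $\psi=1$ gives $h(s)={\rm vol}(X_s)+O(1)$.

Let $a\in Z$.
By Laufer's criterion \cite{La}, a generator of the canonical module of a non-rational Gorenstein surface singularity is not square integrable.
Hence the smooth part of $X_a$ contains compact sets of arbitrarily large volume.
These sets deform to the nearby fibers, so $h(s)\to+\infty$ as $s\to a$.
Since $0\in Z$ and $q$ is bounded, we can shrink $M$ so that $h>|q|+1$.
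This proves (ii).

By the definition of $\circ$ and $E$, there are holomorphic functions $g_k$ with
\[
(E\circ\p_i)F=F\cdot\p_iF+\sum_{k=1}^3g_k\frac{\p F}{\p x_k}.
\]
The vector field $\xi:=E\circ\p_i-\sum_kg_k\,\p/\p x_k$ lifts $E\circ\p_i$ and is tangent to $\{F=0\}$.
The Lie derivative of $\omega_s$ along $\xi$ is $\psi\omega_s$, where
\[
\psi=\frac{\xi\varphi}{\varphi}-\sum_{k=1}^3\frac{\p g_k}{\p x_k}-\p_iF .
\]
Thus $(E\circ\p_i)P=[\psi\omega_s]$.
Since $\psi$ is bounded and $h>1$, statement (iii) follows from \eqref{eq:stokes}.
\end{proof}

\subsection{Key estimate}

For $c\in\CC$, consider the following differential equation on $\cP$, with real time $\tau$:
\begin{equation}\label{eq:flow}
\frac{dx}{d\tau}=\frac{c\,\bar x}{2(x,\bar x)} .
\end{equation}
Along a solution, we have
\[
\frac{d}{d\tau}(x,x)=c,\qquad \frac{d}{d\tau}\Bigl((x,\bar x)^2-|(x,x)|^2\Bigr)=0,
\]
and the plane $W_x$ is constant.
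Hence solutions exist for all time.
Denote by $\Theta_c:\cP\to\cP$ the time-one mapping.
It commutes with $\Gamma$, and its inverse is $\Theta_{-c}$.

By Proposition~\ref{prop:etale}, the equation \eqref{eq:flow} pulls back to $\hM$.
The next proposition shows that its solutions can be continued, however close to $Z$ they start.

\begin{prop}\label{prop:flow}
There is a constant $C$ with the following property.
Let $\hat s\in\hM$ lie over $s$, and suppose that $M$ contains the closed ball of radius $C|c|$ around $s$.
Then the solution in $\hM$ starting at $\hat s$ exists for $0\le\tau\le1$ and stays over this ball.
If $s\notin D$, then it stays over the complement of $D$.
\end{prop}

\begin{proof}
Let $\dot s$ be the velocity of the projection of a solution to $M$.
Outside $D$, the equation \eqref{eq:dual} gives
\[
\kappa\cdot\eta(\dot s,\p_i)=\frac{c}{2h}\bigl(\overline P,\ (E\circ\p_i)P\bigr).
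\]
By Proposition~\ref{prop:riemann} (iii), there is a constant $C$ with $|\dot s|\le C|c|$.
By continuity, this bound holds on all of $\hM$.

Suppose that the solution is defined on $[0,\tau_0)$, where $\tau_0\le1$.
Its projection converges to a point $a$ of the ball.
Since $h$ is bounded along the solution, we have $a\notin Z$ by Proposition~\ref{prop:riemann} (ii).
Each component of $\hM$ over a small neighborhood of $a$ is finite over this neighborhood.
Hence the solution stays in a compact set and extends beyond $\tau_0$.

Finally, the flow commutes with $\Gamma$ and therefore preserves stabilizers.
This gives the last assertion.
\end{proof}

\section{Main Theorem}

Suppose first that $p_g=1$.
Then $\Lambda$ has signature $(2,\mu-2)$, and $\cP$ has two components.
Let $\cB$ be the one containing $P(\hM)$.
It is a component of the expanded symmetric domain of \cite{S4,KST}.

For $x\in\cB$ and $v\in\Lambda\otimes\RR$, let $v_x$ be the orthogonal projection of $v$ to $W_x$.
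The quadratic form
\[
\|v\|_x^2:=2(v_x,v_x)-(v,v)
\]
is positive definite, and $(v_x,v_x)$ is comparable with $|(x,v)|^2$, locally uniformly in $x$.
It follows that $\Gamma$ acts properly discontinuously on $\cB$.
It also follows that the hyperplanes $v^\perp$, with $v$ in one $\Gamma$-orbit in $\Lambda\setminus\{0\}$, form a locally finite family in $\cB$.

\begin{defn}
Let $p_g=1$.
For a $\Gamma$-orbit $O\subset\Lambda$ of vectors of positive square and an integer $k>\mu$, define the \emph{Eisenstein series}
\[
\cE_{k,O}(x):=\sum_{v\in O}(x,v)^{-k},\qquad x\in\cB .
\]
\end{defn}

For $v\in O$, we have $\|v\|_x\le{\rm const}\cdot|(x,v)|$ locally uniformly in $x$.
Hence the series converges to a $\Gamma$-invariant holomorphic function on $\cB$.

\begin{thm}\label{thm:main}
If $M$ is sufficiently small, the following hold.
\begin{enumerate}
\item Let $p_g=1$. Then $M\setminus Z\to\cB/\Gamma$ has finite fibers, and each $\cE_{k,O}\circ P$ extends holomorphically to $M$.
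\item Let $p_g=1$. There are Eisenstein series $\cE_1,\dots,\cE_N$ and a proper analytic subset $A\subset M$ containing $D$ with the following property. Two points of $M\setminus A$ have the same periods if and only if $\cE_1,\dots,\cE_N$ take the same values at them.
\item Let $p_g\ge2$. For every neighborhood $U$ of $0$, there are $\rho,R>0$ such that every irrational $x\in V$ with $|(x,x)-q(0)|<\rho$ and $(x,\bar x)>R$ is a period of infinitely many points of $U\setminus D$.
\item Let $p_g\ge2$. Every $\Gamma$-invariant meromorphic function $\Psi$ on $P(\hM)$ satisfies $d\Psi\wedge d(x,x)=0$.
\end{enumerate}
\end{thm}

By Proposition~\ref{prop:riemann}, the two inequalities in (iii) hold for all periods over a sufficiently small neighborhood of $0$.
Thus (iii) determines the germ of the image up to a set of measure zero.

\begin{cor}\label{cor:finite}
Let $f$ be an arbitrary isolated singularity in $\CC^3$.
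The period mapping $M\setminus D\to H^2(X_{s_*},\CC)/\Gamma$ has finite fibers for small $M$ if and only if $\Lambda$ is non-degenerate and $p_g\le1$.
\end{cor}

\begin{proof}
If $\Lambda$ is degenerate, then $dP$ is degenerate everywhere by \eqref{eq:saito}.
If $p_g=0$, then $f$ is simple and the mapping is injective by \cite{Br1,S2}.
The other cases are covered by Theorem~\ref{thm:main}.
\end{proof}

We prepare two lemmas for the proof of Theorem~\ref{thm:main}.

\begin{lem}\label{lem:separate}
Let $p_g=1$ and $x,x'\in\cB$.
Suppose that $(x,v)\ne0$ for all $v\in\Lambda\setminus\{0\}$, and that all Eisenstein series agree at $x$ and $x'$.
Then $x'\in\Gamma x$.
\end{lem}

\begin{proof}
The function
\[
\sum_{k>\mu}\cE_{k,O}(x)z^k=\sum_{v\in O}\frac{(z/(x,v))^{\mu+1}}{1-z/(x,v)}
\]
is meromorphic on $\CC$, and its set of poles is $(x,O)$.
Hence $(x,O)=(x',O)$ for every $O$.
The vectors of positive square generate $\Lambda$, so $(x,\Lambda)=(x',\Lambda)$.
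This group has rank $\mu$.
Therefore, there is $g\in GL(\Lambda)$ with $(x',v)=(x,gv)$ for all $v$, and $gO=O$ for every $O$.

In particular, $(gv,gv)=(v,v)$ on the Zariski dense set of vectors of positive square.
So $g$ is an isometry and $gx'=x$.
It preserves $\cB$, and hence the orientation of positive planes.

Every class in $\Lambda^*/\Lambda$ has a representative $\ell$ of positive square.
A multiple of $\ell$ lies in one of the orbits $O$, so $g\ell=\gamma\ell$ for some $\gamma\in\Gamma$.
Hence $g\ell\equiv\ell$ modulo $\Lambda$.
By Proposition~\ref{prop:ebeling}, we have $g\in\Gamma$.
\end{proof}

The second lemma is a form of the argument in \cite{Ka,Ve}.
Let $G$ be the identity component of $O(\Lambda\otimes\RR)$.

\begin{lem}\label{lem:dense}
Let $p_g\ge2$ and $x\in\cP$. Then
\[
Gx=\{y\in V~|~(y,y)=(x,x),\ (y,\bar y)=(x,\bar x)\}.
\]
If $x$ is irrational, then $\Gamma x$ is dense in $Gx$.
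\end{lem}

\begin{proof}
Write $W:=W_x$.
The space $W^\perp$ is indefinite and has dimension at least six.
Thus $O(W^\perp)$ meets every component of $O(\Lambda\otimes\RR)$, and the first assertion follows from Witt's theorem.

The identity component $H$ of $O(W^\perp)$ fixes $x$ and is generated by unipotent one-parameter subgroups.
By Proposition~\ref{prop:ebeling}, the group $\Gamma_0:=\Gamma\cap G$ is a lattice in $G$.
By Ratner's theorem \cite{Ra}, the closure of $\Gamma_0H$ is $\Gamma_0L$, where $L\supset H$ is a closed connected subgroup in which $L\cap\Gamma_0$ is a lattice.
It is enough to show that $L=G$.

As a representation of $H$, the Lie algebra of $G$ is
\[
\mathfrak{so}(W^\perp)\oplus(W\otimes W^\perp)\oplus\mathfrak{so}(W).
\]
These are its isotypic components, and $W^\perp$ is absolutely irreducible.
Therefore, the Lie algebra of $L$ is
\[
\mathfrak l=\mathfrak{so}(W^\perp)\oplus(W_1\otimes W^\perp)\oplus\mathfrak l_0,\qquad W_1\subset W,\quad\mathfrak l_0\subset\mathfrak{so}(W).
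\]
If $W_1=W$, then $L=G$.

Otherwise, set $W_2:=W\cap W_1^\perp\ne0$.
Then either $\mathfrak l=\mathfrak{so}(W_2^\perp)$, or $W_2=W$ and $\mathfrak l=\mathfrak{so}(W^\perp)\oplus\mathfrak{so}(W)$.
By Borel's density theorem, the Lie algebra of the Zariski closure of $L\cap\Gamma_0$ lies between $\mathfrak{so}(W_2^\perp)$ and $\mathfrak l$.
It is defined over $\QQ$.
The same is then true of its derived algebra $\mathfrak{so}(W_2^\perp)$, and of the subspace $W_2$ annihilated by the derived algebra.
This contradicts the irrationality of $x$.
\end{proof}

\subsection{Statement {\rm (i)}}

Suppose that $x$ is a period of infinitely many distinct points $s_n$ in a compact subset of $M$.
We may assume that $s_n\to a$.
Since $h(s_n)$ is constant, we have $a\notin Z$.
Choose lifts $\hat s_n\to\hat a$.
The points $P(\hat s_n)$ lie in the closed discrete set $\Gamma x$, so they equal $P(\hat a)$ for large $n$.
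This contradicts Proposition~\ref{prop:etale}.
Hence the fibers are finite after shrinking $M$.

A $\Gamma$-invariant holomorphic function on $\hM$ descends to $M\setminus Z$.
It extends to $M$, since $Z$ lies in an analytic subset of codimension at least two.

\subsection{Statement {\rm (ii)}}

For $v\in\Lambda\setminus\{0\}$, the points of $M\setminus Z$ having a period orthogonal to $v$ form a hypersurface, possibly empty.
Its closure $D_v$ in $M$ is analytic by the Remmert--Stein theorem.

Regard the Eisenstein series $\cE$ as functions on $M$.
The germs of $\cE(a)-\cE(b)$ at $(0,0)\in M\times M$ generate an ideal.
Choose $\cE_1,\dots,\cE_N$ giving generators of it.
Let $\Sigma_1,\dots,\Sigma_m$ be irreducible representatives of the branches of its zero set.
Every function $\cE(a)-\cE(b)$ vanishes on every $\Sigma_j$.

Suppose that $\Sigma_j$ is contained in none of $D\times M$, $M\times D$ and $D_v\times M$.
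By Baire's theorem, its points outside all of these sets are dense.
At such a point $(a,b)$, the points $a$ and $b$ have the same periods by Lemma~\ref{lem:separate}.
Since $\cB/\Gamma$ is Hausdorff, the same holds for all $(a,b)\in\Sigma_j$ with $a,b\notin D$.

Let $A$ be the union of $D$ and of finitely many $D_v$, chosen so that every other $\Sigma_j$ lies in $A\times M$ or $M\times A$.
The statement follows after shrinking $M$.

\subsection{Statement {\rm (iii)}}

Choose a short path in $U\setminus D$ tending to $0$.
By Proposition~\ref{prop:riemann}, the function $h^2-|q|^2$ takes all sufficiently large values along it.
Hence, if $R$ is large and $x$ satisfies the two inequalities, the path contains a point $s$ with
\[
h(s)^2-|q(s)|^2=(x,\bar x)^2-|(x,x)|^2 .
\]
Set $c:=(x,x)-q(s)$.
If the path and $\rho$ are small enough, Proposition~\ref{prop:flow} gives a point $s'$ in the interior of $U\setminus D$ with $q(s')=(x,x)$ and $h(s')=(x,\bar x)$.

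A branch of $P$ maps a small ball around $s'$ isomorphically onto an open subset of $V$.
By Lemma~\ref{lem:dense}, this subset meets $Gx$ and therefore contains infinitely many points of $\Gamma x$.
Their inverse images are the required points.

\subsection{Statement {\rm (iv)}}

Let $x$ be an irrational point at which $\Psi$ is holomorphic.
By Lemma~\ref{lem:dense}, the function $\Psi$ is constant on $Gx$ near $x$.
The complex span of the tangent space of $Gx$ is $\mathfrak{so}(V)x=x^\perp$, which is the kernel of $d(x,x)$.
So $d\Psi\wedge d(x,x)$ vanishes at $x$.
Such points are dense, and the proof of Theorem~\ref{thm:main} is complete.
\qed

\section{Torelli Theorem and Jacobi's Inversion}

In this section, $f$ is weighted homogeneous, with $w_i$, $d$ and $\varepsilon$ as in the introduction.
Set $\deg s_i:=d-\deg\phi_i$.
We take $B$ to be a weighted ball, so that the unit circle acts on $B\times M$.

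By the homogeneity axiom for primitive forms, the class $\zeta$ is weighted homogeneous.
Since $\varphi(0;0)\ne0$, we may replace $\varphi$ by its part of degree zero.
Then
\begin{equation}\label{eq:homog}
P(\lambda\cdot s)=\lambda^{\varepsilon}P(s)
\end{equation}
by analytic continuation in $\lambda$, and $r-1=\varepsilon/d$.
Since $f$ is not simple and $r\ne1$, we have $\varepsilon\le-1$.

\begin{thm}\label{thm:torelli}
There is a neighborhood $U$ of $0$ such that $P$ is injective on $\hU$ if and only if $\varepsilon=-1$.
\end{thm}

\subsection{The case $\varepsilon\le-2$}

Set $\lambda:=\exp(2\pi\sqrt{-1}/\varepsilon)\ne1$.
By \eqref{eq:homog}, the points $s$ and $\lambda\cdot s$ have the same periods.
It is enough to show that $\lambda$ acts non-trivially on $M$.

Suppose that it acts trivially.
Then $\lambda^d=1$, since $\deg s_1=d$.
As $f$ has corank at least two, two of the variables occur among the $\phi_i$.
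Hence $\lambda^{w_i}=1$ for two indices $i$, and $\lambda^\varepsilon=1$ gives the same for the third.
This is impossible, since the weights have no common factor.

\subsection{The hypersurface $q=0$}

From now on, let $\varepsilon=-1$.
The genus of the curve $\{f=0\}\subset\PP(w_1,w_2,w_3)$ is the number of monomials of degree one, and $p_g$ is the number of monomials of degree at most one.
Since $\Lambda$ is non-degenerate, the genus is zero.
Thus $p_g=1$ and no weight equals one.

The socle of the Jacobian ring has degree $3d-2(w_1+w_2+w_3)=d+2$.
By duality, the part of degree $d+1$ is zero.
So we may assume that $\deg s_\mu=-2$ and $\deg s_i\ge0$ for $i<\mu$.
Set $M_0:=\{s\in M~|~s_\mu=0\}$.
The function $q$ has degree $-2$ and $dq\ne0$.
Therefore, after shrinking $M$,
\begin{equation}\label{eq:M0}
M_0=\{q=0\}.
\end{equation}
For degree reasons, the restriction of $\varphi$ over $M_0$ depends only on the parameters of degree zero.

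For $s\in M_0$, write $F_s:=F(\cdot\,;s)$, and let $f_s$ be its part of degree $d$.
Set $Y_s:=\{F_s=0\}\subset\CC^3$.
By homogeneity, $Y_s$ is smooth outside $B$ and transversal to all larger weighted spheres.
Hence $X_s$ is a deformation retract of $Y_s$.

We recall the compactification of \cite{Pi,S3}.
Let $\overline Y_s$ be the closure of $Y_s$ in $\PP(1,w_1,w_2,w_3)$.
The curve at infinity is $C_s:=\{f_s=0\}\simeq\PP^1$.
Since $d=1+w_1+w_2+w_3$, the form $\omega_s$ extends without zeros to the orbifold charts along $C_s$.
Hence the singular points of $\overline Y_s$ on $C_s$ are of type $A$.
They are exactly the points of $C_s$ with non-trivial isotropy, which we call \emph{marked}.
There are at least three of them, since otherwise the link would be a lens space and $f$ would be simple.

For $s\in M_0\setminus D$, the minimal resolutions $\widetilde Y_s$ of $\overline Y_s$ form a smooth family of K3 surfaces.
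Let $L_0,\dots,L_l$ be the components of $\widetilde Y_s\setminus Y_s$, where $L_0$ is the proper transform of $C_s$.
They are $(-2)$-curves, and we number them consistently over $M_0$.
Since the link is a rational homology sphere, there is an orthogonal decomposition
\begin{equation}\label{eq:decomp}
H_2(\widetilde Y_s,\QQ)=H_2(Y_s,\QQ)\oplus\langle L_0,\dots,L_l\rangle_\QQ .
\end{equation}

\begin{lem}\label{lem:iso}
Let $\hat a,\hat b\in\hM$ lie over $a,b\in M_0\setminus D$, and suppose that $P(\hat a)=P(\hat b)$.
Let $\gamma:H_2(Y_a,\ZZ)\to H_2(Y_b,\ZZ)$ be the isometry determined by $\hat a$ and $\hat b$.
Then $\gamma$ is induced by an isomorphism $\Phi:\widetilde Y_a\to\widetilde Y_b$ such that $\Phi^*\omega_b=\omega_a$ and $\Phi(L_j)=L_j$ for all $j$.
\end{lem}

\begin{proof}
The isometry $\gamma$ is the composite of an element of the monodromy group and the parallel transport along a path in $M_0\setminus D$.
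The former is a product of reflections in $(-2)$-classes of $H_2(Y_a,\ZZ)$.
Hence both extend to isometries of the integral homology of the K3 surfaces which preserve the classes of the $L_j$.
By \eqref{eq:decomp}, the resulting extension of $\gamma$ sends $[\omega_a]$ to $[\omega_b]$.

The curve $C_a$ is ample on $\overline Y_a$.
So there is a divisor $\sum m_jL_j$ with all $m_j>0$ which has positive degree on every $L_j$.
By Nakai's criterion, it is ample on both surfaces.
The Torelli theorem \cite{PS} states that a Hodge isometry of projective K3 surfaces which sends an ample class to an ample class is induced by an isomorphism.
This gives $\Phi$.
Finally, an irreducible $(-2)$-curve is determined by its class.
\end{proof}

\begin{lem}\label{lem:M0}
If $a$ and $b$ in Lemma~\ref{lem:iso} are sufficiently close to $0$, then $\hat a=\hat b$.
\end{lem}

\begin{proof}
The regular functions on $Y_s$ with a pole of order at most $n$ along $L_0$ are the restrictions of the polynomials of degree at most $n$.
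Hence $\Phi$ is given by polynomials $\Phi_i$ of degree at most $w_i$, which are unique since $w_i<d$.
The same holds for $\Phi^{-1}$.
Thus $\Phi$ extends to an automorphism of $\CC^3$, and
\[
F_b\circ\Phi=\lambda F_a
\]
for some $\lambda\ne0$.
Let $\Phi^0$ be the graded automorphism formed by the parts of degree $w_i$.
Then $f_b\circ\Phi^0=\lambda f_a$.
The mappings $\Phi$ and $\Phi^0$ have the same constant Jacobian.
Therefore, $\Phi^0$ also matches the forms
\[
\omega^0_s:={\rm Res}\,\frac{\varphi\,dx_1\wedge dx_2\wedge dx_3}{f_s},\qquad s=a,b.
\]

\smallskip
\noindent\emph{Step 1: $\Phi^0$ tends to the identity as $a,b\to0$.}
The induced isomorphism $C_a\to C_b$ respects the numbering of the marked points.
There are at least three of them, so it tends to the identity of $C_0$.
Over a small disc of $C_s$ without marked points, choose coordinates $(z,y)$ on the cone $\{f_s=0\}$, depending holomorphically on $s$, with $\deg z=0$ and $\deg y=1$.
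In these coordinates,
\[
\omega^0_s=g_s(z)\,y^{-2}dy\wedge dz,\qquad \Phi^0(z,y)=(\sigma(z),\,m(z)y),
\]
where $g_s$ has no zeros and $\sigma(z)\to z$.
The equality of the forms gives $m=g_b(\sigma)\sigma'/g_a\to1$.
A non-zero polynomial of degree less than $d$ does not vanish on an open subset of $\{f=0\}$.
Hence the coefficients of $\Phi^0$ converge to those of the identity.
In particular, $\lambda\to1$.

\smallskip
\noindent\emph{Step 2: a linear statement.}
Let $s\in M_0$ be small and $n\ge0$.
Suppose that
\begin{equation}\label{eq:linear}
\sum_{i=1}^3\xi_i\frac{\p f_s}{\p x_i}+\sum_{\deg s_j=n}c_j\phi_j=0,
\end{equation}
where $\xi_i$ is homogeneous of degree $w_i-n$ and $c_j\in\CC$.
We claim that all $c_j$ and $\xi_i$ vanish.
The $c_j$ vanish because the $\phi_j$ form a basis of the Jacobian ring of $f_s$.
The vector field $\sum\xi_i\,\p/\p x_i$, which has degree $-n$, is then a polynomial combination of the Koszul relations among the partial derivatives.
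These relations have degrees $d-w_i-w_j>0$, so the vector field is zero.

\smallskip
\noindent\emph{Step 3: $\Phi$ is the identity.}
Consider the mapping $(g,s)\mapsto f_s\circ g$, where $g$ is a graded automorphism of $\CC^3$ and $s$ runs over the parameters of degree zero.
By Step 2 with $n=0$, it is an immersion at $({\rm id},0)$, and hence injective nearby.
Let $\nu$ be the $d$-th root of $\lambda$ close to $1$.
We have $f_b(\Phi^0({\bf x}))=f_a(\nu\cdot{\bf x})$.
By Step 1, it follows that $f_a=f_b$ and $\Phi^0({\bf x})=\nu\cdot{\bf x}$.
Then $\omega_a^0=\omega_b^0$, and this form has degree $-1$.
So $\nu=1$, $\lambda=1$ and $\Phi^0={\rm id}$.

Suppose that $\Phi\ne{\rm id}$ or $a\ne b$.
Let $n\ge1$ be the least integer such that some $\Phi_i$ has a non-zero part $\xi_i$ of degree $w_i-n$, or $a_j\ne b_j$ for some $j$ with $\deg s_j=n$.
The part of degree $d-n$ of the equation $F_b\circ\Phi=F_a$ is \eqref{eq:linear}, with $s=a$ and $c_j=b_j-a_j$.
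This contradicts Step 2.
Therefore, $a=b$ and $\gamma={\rm id}$, which means that $\hat a=\hat b$.
\end{proof}

\subsection{The case $\varepsilon=-1$}

Let $U$ be a small neighborhood of $0$.
Let $\hat a,\hat b$ lie over $U\setminus D$, with $P(\hat a)=P(\hat b)=x$.
Since $q(0)=0$, the number $c:=-(x,x)$ is small.
By Proposition~\ref{prop:flow}, the solutions of \eqref{eq:flow} starting at $\hat a$ and $\hat b$ exist up to time one.
They stay close to $0$ and outside $D$.

Both end points have the period $\Theta_c(x)$, whose square is zero.
By \eqref{eq:M0}, they lie over $M_0$.
By Lemma~\ref{lem:M0}, they coincide.
The uniqueness of solutions now gives $\hat a=\hat b$.

Thus the local isomorphism $P$ is injective on a dense open subset of $\hU$, and hence on $\hU$.
This completes the proof of Theorem~\ref{thm:torelli}.
\qed

\subsection{Inversion of the period mapping}

For $x\in\cB$, set $\pi(x):=\Theta_{-(x,x)}(x)$.
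This is a $\Gamma$-equivariant retraction of $\cB$ onto the cone $\{(x,x)=0\}$.
For small $\rho>0$, let $\mathcal C_\rho$ be the set of periods of the points $s\in M_0\setminus Z$ with $|s|<\rho$, and define
\[
\Omega_\rho:=\{x\in\cB~|~|(x,x)|<\rho,\ \pi(x)\in\mathcal C_\rho\}.
\]

\begin{cor}\label{cor:inversion}
Let $\varepsilon=-1$ and let $M$ be sufficiently small. Set $\Omega:=P(\hM)$.
\begin{enumerate}
\item The period mapping induces an isomorphism $M\setminus Z\simeq\Omega/\Gamma$ onto an open subset of $\cB/\Gamma$.
\item We have $\cO(M)=\cO(\Omega)^\Gamma$. In particular, the flat coordinates are $\Gamma$-invariant holomorphic functions on $\Omega$, and one of them can be taken to be $(x,x)$.
\item Finitely many Eisenstein series define a holomorphic mapping $M\to\CC^N$ which is injective outside a proper analytic subset.
\item For every neighborhood $U$ of $0$, the set $P(\hU)$ contains some $\Omega_\rho$. Conversely, every $\Omega_\rho$ contains some $P(\hU)$.
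\end{enumerate}
\end{cor}

\begin{proof}
Statement (i) follows from Theorem~\ref{thm:torelli} and Proposition~\ref{prop:etale}.
Statement (ii) follows from (i), the equality $\cO(M\setminus Z)=\cO(M)$ and Proposition~\ref{prop:riemann} (i).
Statement (iii) follows from (i) and Theorem~\ref{thm:main} (ii).
For (iv), apply Proposition~\ref{prop:flow} with $c=(x,x)$ and with $c=-(x,x)$, and use \eqref{eq:M0}.
\end{proof}

\begin{rem}
For the $14$ exceptional singularities, Looijenga \cite{Lo3} determined the periods of the whole family $\{s_\mu=0\}\simeq\CC^{\mu-1}$.
Together with (iv), his description determines the germ of the period domain of the universal unfolding.
A flat structure on $\cB/\Gamma$ was proposed in \cite{KST}.
Statement (i) provides one on the open subset $\Omega/\Gamma$.
\end{rem}

\section{An Example}

For $\varepsilon\le-2$, we disproved injectivity by means of a symmetry of $f$.
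The following example shows that dividing by this symmetry need not restore injectivity, even if $p_g=1$.

\begin{prop}
Let $f=x_1^2+x_2^3+x_3^{11}$.
Every neighborhood of $0$ in $M$ contains twelve points which have the same periods and lie in distinct orbits of the weighted $\CC^*$-action.
\end{prop}

\begin{proof}
Here $\mu=20$, $\varepsilon=-5$ and $p_g=1$.
The lattice $\Lambda$ is unimodular, since $2,3,11$ are pairwise coprime.

Choose twelve points $p_1,\dots,p_{12}\in\PP^1$ such that no non-trivial automorphism of $\PP^1$ preserves their union.
Let $b$ be a binary form of degree twelve vanishing at these points.
Let $S$ be the elliptic K3 surface $x_1^2+x_2^3+b=0$, and let $\omega$ be a non-zero holomorphic $2$-form on it.

For each $i$, choose an affine coordinate $x_3$ in which $p_i=\infty$ and the sum of the other eleven points is zero.
This identifies the complement in $S$ of the zero section and the fiber over $p_i$ with a surface
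\[
x_1^2+x_2^3+x_3^{11}+b_9x_3^9+\dots+b_0=0 .
\]
Let $s^{(i)}\in\CC^\mu$ be the corresponding parameter.
By the choice of the $p_i$, these twelve points lie in distinct $\CC^*$-orbits.

Only parameters of positive degree occur, so $\varphi$ is constant on these surfaces.
By \eqref{eq:homog}, we can rescale each $s^{(i)}$ so that $\omega_{s^{(i)}}$ corresponds to $\omega$.
Replacing $\omega$ by a large multiple, we bring all $s^{(i)}$ as close to $0$ as we wish.

The Milnor lattice of each $s^{(i)}$ is unimodular of rank $20$.
Hence it is the whole orthogonal complement of the zero section and a fiber in $H_2(S,\ZZ)$, which does not depend on $i$.
Therefore, a period of $s^{(i)}$ is carried to a period of $s^{(j)}$ by an isometry of $\Lambda$.
This isometry preserves $\cB$, so it belongs to $\Gamma$ by Proposition~\ref{prop:ebeling}.
\end{proof}

\end{document}
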